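\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Bez}{\mathfrak{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
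\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\id}{id}

\title[Quantum cohomology and Bezoutians]{Quantum cohomology and Bezoutians\\ from Lagrangian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
J.~Smith showed that if $L\subset X$ is a monotone Lagrangian torus then the Jacobian rings of the isolated critical points of its superpotential are factors of $\QH^*(X)$. We prove an identity which contains this theorem and requires neither isolatedness nor monotonicity: the closed--open map sends the diagonal class of $X$ to the Bezoutian of the superpotential, up to a unit. It follows that embedded points of the critical scheme also contribute to $\QH^*(X)$, and that at isolated points the Poincar\'e pairing is a residue pairing. We show that a non-monotone torus is automatically unobstructed near an isolated critical point of its leading-order potential, and we settle Smith's conjectures on smoothness and on uniqueness of toroidal generators. For non-monotone tori, the standard properties of the Fukaya category, including the Cardy relation, are taken as input.
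\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Let $X$ be a closed symplectic $2n$-manifold and $L\subset X$ an oriented spin Lagrangian torus. For monotone $L$, Smith \cite[Theorem A]{Smith} proved that a closed--open map takes $\QH^*(X)$ onto the Jacobian ring of the superpotential, localised at the isolated critical points, and that this ring splits off as a direct factor. We extend his theorem to non-isolated critical points and to non-monotone tori, and we compute the Poincar\'e pairing on the factor. All three extensions come from one formula.

We work in two settings.
\begin{itemize}
\item[(M)] The torus $L$ is monotone and $\kk$ is any field. The superpotential $W\in\kk[\rH_1(L;\ZZ)]$ counts discs of Maslov index $2$, and its critical points are taken in $\rH^1(L;\kk^\times)$.
\item[(N)] The torus $L$ is arbitrary and $\kk=\Lambda$ is the Novikov field over $\CC$, with variable $T$, valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. A bulk deformation in $\rH^{\mathrm{even}}(X;\Lambda_+)$ is allowed.
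\end{itemize}

In setting (N) the superpotential needs a definition. Each $\rho\in\rH^1(L;\CC^\times)$ gives curved $A_\infty$-operations $m_k$ on $\rH^*(L;\Lambda_0)$, and for odd $b$ we put $m_0^b=\sum_{k\geq0}m_k(b,\dots,b)$. Fix a basis $e_1,\dots,e_n$ of $\rH^1(L;\ZZ)$ and write $x=\sum x_ie_i$. Let $H'\subset\rH^*(L;\CC)$ be the sum of the parts of odd degree at least $3$. Let $\cO$ be the ring of series $\sum_jT^{E_j}g_j$ with $g_j\in\CC[[x_1,\dots,x_n]]$ and $0\leq E_j\to\infty$.

\begin{definition}
A \emph{chart} at $\rho$ is an element $b(x)=x+c(x)$, with $c\in H'\otimes\cO$, such that $m_0^{b(x)}=W(x)\cdot1$ for some $W\in\cO$. We fix at most one chart for each $\rho$. A \emph{critical point} is a point $p\in\Lambda_+^n$ of one of these charts at which $dW$ vanishes.
\end{definition}

The unobstructedness hypothesis proposed in \cite[Remark 1.9(ii)]{Smith} is the case $c=0$.

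In either setting, a critical point $p$ defines an object $L_p$ of the Fukaya category. Let $R_p$ be the ring of formal functions at $p$ and let $J_p=R_p/(\partial_1W,\dots,\partial_nW)$. The point $p$ is \emph{isolated} if $J_p$ is finite-dimensional. Let $\HF_p$ be the Floer cohomology of $L$ with coefficients in $R_p$. It contains $J_p$ as the multiples of the unit, and equals $J_p$ if $p$ is isolated. The closed--open map gives a unital algebra homomorphism
\[
\kappa_p:\QH^*(X)\to\HF_p .
\]
In setting (M) this is the completion at $p$ of the map $\CO^0_{\mathbf L}$ of \cite{Smith}.

Choose power series $B_{ij}(x,y)$ with $\partial_jW(y)-\partial_jW(x)=\sum_i(y_i-x_i)B_{ij}$. The \emph{Bezoutian} $\beta_p$ is the class of $\det B$ in $J_p\mathbin{\widehat\otimes}J_p$. By Lemma~\ref{lemBez} it is a non-degenerate tensor in $\Bez_p\otimes\Bez_p$ for a unique finite-dimensional ideal $\Bez_p\subset J_p$. If $p$ is isolated then $\Bez_p=J_p$. If the critical locus has dimension $1$ at $p$ then $\Bez_p$ is the largest finite-dimensional ideal of $J_p$.

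Let $\Delta_X\in\QH^*(X)^{\otimes2}$ be the diagonal class, that is, the tensor inverse to the Poincar\'e pairing.

\begin{mainthm}\label{thmA}
In either setting, there are units $u_p\in J_p$ such that for all critical points $p$ and $q$, isolated or not,
\begin{equation}\label{eqMain}
(\kappa_p\otimes\kappa_q)(\Delta_X)=
\begin{cases}\pm(u_p^{-1}\otimes u_p^{-1})\,\beta_p&\text{if }p=q,\\0&\text{if }p\neq q.\end{cases}
\end{equation}
The sign depends only on $n$ and on conventions. Consequently:
\begin{enumerate}
\item The image of $\QH^{\mathrm{even}}(X)\to\prod_p\HF_p$ contains $\bigoplus_p\Bez_p$.
\item The map $\kappa:\QH^*(X)\to\prod_{p\text{ isolated}}J_p$ is surjective. If $K$ is its kernel then $\QH^*(X)=K\times K^\perp$ as algebras, and $\kappa$ restricts to an isomorphism on $K^\perp$.
\item This isomorphism takes the Poincar\'e pairing to
\[
(g,h)\mapsto\pm\sum_p\Res_p\frac{u_p^2\,gh\,dx_1\cdots dx_n}{\partial_1W\cdots\partial_nW}.
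\]
\end{enumerate}
\end{mainthm}

Part (ii) in setting (M) is Smith's theorem. In setting (N), $u_p$ is the integral over $L$ of the Floer product of $\partial_1b,\dots,\partial_nb$. For degree reasons it is $\pm1$ if $b=x$, there is no bulk deformation, and all non-constant stable discs have positive Maslov index.

\begin{maincor}\label{corB}
We have $\sum_p\dim\Bez_p\leq\dim\rH^{\mathrm{even}}(X;\kk)$. If the critical locus has dimension at most $1$, then every finite-dimensional ideal of $J_p$ lies in the image of $\kappa_p$, and the total length of the isolated and embedded points of the critical scheme is at most $\dim\rH^{\mathrm{even}}(X;\kk)$.\hfill$\qed$
\end{maincor}

We would like to apply Theorem~\ref{thmA} to a torus which is not known to be unobstructed. Fix $\rho$, expand $m_0^x$ in powers of $T$, and take the first coefficient that is not a constant multiple of $1$. Let $W^{\min}\in\CC[[x]]$ be its component in $\rH^0(L)$, or zero if there is no such coefficient. The other components are obstructions, and we impose no condition on them. For instance, suppose that among the non-constant stable discs of least area, those of index $2$ are counted by a non-constant Laurent polynomial. By the divisor axiom \cite{Fukaya}, $W^{\min}$ is then the expansion of this polynomial at $\rho$.

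\begin{mainthm}\label{thmC}
Let $L$ be any Lagrangian torus, in setting \textup{(N)}. If $W^{\min}$ has an isolated critical point at $0$, of Milnor number $r$, then there is a chart at $\rho$ with isolated critical points whose Milnor numbers sum to $r$. Hence $\QH^*(X)$ has a factor of dimension $r$, and the factors for different $\rho$ are orthogonal.

If $n\leq2$ then $b=x$ is a chart as soon as the $\rH^0(L)$-component of $m_0^x$ is non-constant.
\end{mainthm}

For isolated $p$, write $Q_p\subset K^\perp$ for the local factor corresponding to $J_p$. The smoothness assertion below was conjectured in \cite[Remark 1.9(iii)]{Smith}.

\begin{mainthm}\label{thmD}
In setting \textup{(N)}, let $p$ be an isolated critical point. Then the Floer $A_\infty$-algebra of $L_p$ is homologically smooth. The object $L_p$ split-generates the summand of the Fukaya category belonging to $Q_p$, and the split-closed triangulated envelope of this summand is the matrix factorisation category $\mf(R_p,W-W(p))$.
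\end{mainthm}

Our last result proves the conjecture on toroidal generators stated before \cite[Theorem E]{Smith}.

\begin{mainthm}\label{thmE}
In either setting, let $L_p$ and $L'_{p'}$ be objects of the Fukaya category given by isolated critical points for two tori. If $Q_p=Q_{p'}$ then $L'_{p'}$ is quasi-isomorphic to $L_p$ or to $L_p[1]$.
\end{mainthm}

The proof in \cite{Smith} deduces non-degeneracy of the Mukai pairing from smoothness, which is not available at a non-isolated point. We instead compute the pairing. The Floer complex between two independently deformed copies of $L_p$ is the Koszul matrix factorisation of $W(y)-W(x)$. The Mukai pairing is a supertrace on this complex, and the supertrace equals $\det B$. The Cardy relation then gives \eqref{eqMain}.

\begin{remark}[Earlier work]
Sanda \cite{Sanda} obtained field factors of $\QH^*(X)$ from non-degenerate critical points, for tori whose discs all have positive index. For toric fibres, Fukaya--Oh--Ohta--Ono \cite{FOOO} identified $\QH^*(X)$ with the Jacobian ring, and computed the pairing when $W$ is Morse. Cho--Lee--Shin \cite{CLS} found the correction factor $u_p^2$. They verified the formula in (iii) for toric manifolds with Morse potential and for one orbifold sphere, and left the general case open.

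Proposition~\ref{propMukai} borrows their idea of trading Floer products for derivatives of a differential inside a supertrace. Its last step is a form of Polishchuk--Vaintrob's calculation of the Chern character of the diagonal \cite{PV}. Self-duality of the finite-length part of a one-dimensional Jacobian ring is due to van Straten--Warmt \cite{vSW}. The exponent used to define $W^{\min}$ is modelled on the invariant $\Psi$ of \cite{STV}, and the proof of Theorem~\ref{thmC} was suggested by Auroux's view of the curvature as a polyvector field \cite{Auroux}.
\end{remark}

\begin{remark}[Foundations]
We use three properties (F1)--(F3) of the string maps, stated in Section~\ref{sscMaps}. In setting (M) they are among those quoted in \cite{Smith}. In setting (N), the category and the maps are constructed by Abouzaid--Fukaya--Oh--Ohta--Ono \cite{AFOOO}, who establish (F1) and (F2). Property (F3) is the Cardy relation, in the form used in \cite[Section 4]{Sanda} and \cite[Section 4.3]{GPS}. We do not derive this form from the statements of \cite{AFOOO}. In setting (N) it is therefore a standing hypothesis, as it is in \cite{Sanda} and in \cite[Remark 1.9(i)]{Smith}.

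Following \cite{AFOOO}, we allow bounding cochains with coefficients in $\Lambda_0$. Theorem~\ref{thmC} needs coefficients outside $\Lambda_+$ only if an obstruction occurs at the same order as $W^{\min}$.
\end{remark}

\begin{remark}[What remains]
We prove nothing for tori that have no chart. For $n\geq3$ one might hope to replace $W^{\min}$ in Theorem~\ref{thmC} by the whole $\rH^0(L)$-component of $m_0^x$. Section~\ref{sscSharp} shows that existence of a chart would then not follow from the $A_\infty$-relations.
\end{remark}

\subsection{Mirror symmetry picture}

The following heuristic is not used in the proofs. One expects $\QH^*(X)$ to be the hypercohomology of the Koszul complex of $dW$ on a mirror variety $Y$, of which $L$ sees only an open piece. As Smith points out, the contribution of a positive-dimensional critical locus depends on how it is compactified in $Y$. However, a class in hypercohomology with support at a point $p$ extends by zero to any $Y$. The ideal $\Bez_p$ should be thought of as the image of these classes.

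\subsection{The Bezoutian}

Let $R=\kk[[x_1,\dots,x_n]]$, with maximal ideal $\n$. Take $f_1,\dots,f_n\in\n$, and write $J=R/(f)$ and $K(f)$ for the Koszul complex. Put $S=\kk[[x,y]]$ and $t_i=y_i-x_i$. For $\phi\in R$ let $\nabla\phi\in S^n$ be any vector with $\phi(y)-\phi(x)=\sum t_i(\nabla\phi)_i$. Let $B$ be the matrix with columns $\nabla f_j$, and let $\beta$ be the class of $\det B$ in $J\mathbin{\widehat\otimes}J$.

Two choices of $\nabla f_n$ differ by $\iota_t\eta$ for some $\eta\in\bigwedge^2S^n$, where $\iota_t$ is contraction with $t$. Apply $\iota_t$ to the equation $\nabla f_1\wedge\dots\wedge\nabla f_{n-1}\wedge\eta=0$. This shows that $\det B$ changes by an element of the ideal generated by the $f_j(y)-f_j(x)$ with $j<n$. The same holds for each column, so $\beta$ is independent of choices. In particular it is symmetric in $x$ and $y$.

A linear functional on $R$ or $J$ is \emph{continuous} if it kills a power of $\n$. Define
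\[
\Bez=\{\delta_x(\beta):\delta\text{ a continuous functional on }J\}\subset J,
\]
where $\delta_x$ means $\delta$ applied in the variables $x$.

\begin{lemma}\label{lemBez}
\begin{enumerate}
\item $\Bez$ is a finite-dimensional ideal and $\beta$ is a non-degenerate tensor in $\Bez\otimes\Bez$. For $g\in J$ we have $g(x)\beta=g(y)\beta$.
\item $\Bez$ annihilates $\rH_k(K(f))$ for $k>0$.
\item If $J$ is finite-dimensional then $\Bez=J$, and $\beta$ is inverse to the residue pairing.
\item If $J$ has Krull dimension at most $1$ then $\Bez$ consists of all elements killed by a power of $\n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cramer's rule gives $t_i\beta=0$, and hence $g(x)\beta=g(y)\beta$. So $\delta\mapsto\delta_x(\beta)$ is $R$-linear, and $\Bez$ is an ideal whose elements are killed by powers of $\n$. As $J$ is Noetherian, $\Bez$ is finite-dimensional. By definition $\beta\in J\otimes\Bez$, and no smaller subspace can replace $\Bez$ here. Symmetry gives the rest.

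(ii) Suppose $\delta$ kills $\n^N$, and work over $(J/\n^N)[[y]]$. In this ring $t$ is a regular sequence and $f_j(y)=\sum t_iB_{ij}$. Thus $\bigwedge B$ is a chain map $K(f(y))\to K(t)$. Its transpose under Koszul self-duality is a chain map in the other direction, and the composite is multiplication by $\det B$. Since $K(t)$ is exact in positive degrees, $\det B\cdot z(y)$ is a boundary for each cycle $z\in K(f)$ of positive degree. Now apply $\delta_x$.

(iii) Scheja and Storch \cite{SS} show that the residue functional on a finite-dimensional complete intersection satisfies $\Res_x(\beta)=1$. By (i) we get $\Res_x(g(x)\beta)=g$ for all $g$.

(iv) Replacing $f$ by $Uf$ with $U\in\mathrm{GL}_n(R)$ multiplies $\beta$ by a unit. By prime avoidance we may therefore assume that $C=R/(f_1,\dots,f_{n-1})$ has dimension $1$. For $\phi\in R$ put
\[
[\phi]=\det(\nabla f_1,\dots,\nabla f_{n-1},\nabla\phi)\in C\mathbin{\widehat\otimes}C .
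\]
We saw above that this is independent of the choice of $\nabla\phi$. Hence $[\phi\psi]=\phi(x)[\psi]+\psi(y)[\phi]$, and $[\phi]$ depends only on the image of $\phi$ in $C$.

Let $g\in C$ have image in $J$ killed by a power of $\n$. Choose a parameter $s$ of $C$ and an element $h$ with $hf_n=sg$. Then
\[
h(x)[f_n]+f_n(y)[h]=s(x)[g]+g(y)[s].
\]
Let $\Res$ be the residue functional of $C/(s)$. The functional $\delta=\Res(h\,\cdot\,)$ kills multiples of $f_n$, so it is a continuous functional on $J$. Apply $\Res_x$ to the last equation and reduce modulo $f_n(y)$ to get $\delta_x(\beta)=g\Res_x[s]$ in $J$. By (iii), $\Res_x[s]\equiv1$ modulo $s$. Since $sg=0$ in $J$, we obtain $g\in\Bez$.
\end{proof}

\subsection{Structure of the paper}

Section~\ref{secCardy} proves the case $p=q$ of \eqref{eqMain} for any object carrying what we call a Clifford family. Section~\ref{secProofs} finds such families on tori and deduces the main results. Section~\ref{secExamples} contains two examples.

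\section{The Bezoutian from the Cardy relation}\label{secCardy}

\subsection{The string maps}\label{sscMaps}

Our $A_\infty$-categories are $\ZZ/2$-graded, with the signs in the $A_\infty$-relations as in \cite{Sanda}. We compose from left to right, using $a\cdot a'=(-1)^{|a|}m_2(a,a')$. Then $d=m_1$ obeys the usual Leibniz rule. Unspecified signs depend only on $n$ and on the parities of the inputs.

Let $\cF$ be the Fukaya category on finitely many objects, with no morphisms between objects of different potential values. Let $\langle\ ,\ \rangle_X$ be the Poincar\'e pairing. We use the following properties of the maps $\CO:\QH^*(X)\to\HH^*(\cF)$ and $\OC:\HH_*(\cF)\to\QH^{*+n}(X)$.
\begin{itemize}
\item[(F1)] $\CO$ is a unital algebra homomorphism.
\item[(F2)] There is a functional $\tr$ of parity $n$ on $\HH_*(\cF)$ such that $\tr(a\cdot a')$ is a perfect pairing between the cohomologies of opposite morphism spaces, and
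\[
\langle\alpha,\OC(h)\rangle_X=\pm\tr(\CO(\alpha)\cap h).
\]
\item[(F3)] $\langle\OC(h),\OC(h')\rangle_X=\pm\langle h,h'\rangle_{\mathrm{Muk}}$, where the right-hand side is the Mukai pairing.
\end{itemize}
For setting (M), see \cite[Sections 2.5--2.8]{SheridanFano} and \cite[Theorem 31]{Ganatra}, as recalled in \cite[Sections 2.3--2.4]{Smith}. There (F3) for different potential values holds because the two images lie in different generalised eigenspaces of $c_1\star$ \cite[Proposition 2.3]{Smith}. In setting (N), $\cF$ is cyclic, and $\tr$ integrates the length-zero part of a Hochschild chain over the Lagrangian.

These properties are invariant under quasi-isomorphism. We may thus take $\cF$ strictly unital with finite-dimensional morphism spaces, and use normalised Hochschild complexes. The Mukai pairing of $a_0[a_1|\cdots|a_s]$ and $a_0'[a_1'|\cdots|a_t']$ is then the sum of the supertraces, with Koszul signs, of the maps
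\begin{equation}\label{eqMukai}
z\mapsto m\big(a_{i+1},\dots,a_0,\dots,a_j,m(a_{j+1},\dots,a_i,z,a'_{k+1},\dots,a'_0,\dots,a'_l),a'_{l+1},\dots,a'_k\big);
\end{equation}
see \cite[Proposition 5.22]{SheridanHodge} or \cite[Section 2.4]{Sanda}. The formula vanishes on degenerate chains. The pairing is zero between classes supported on two objects whose Floer cohomology with each other vanishes \cite[Section 2.4]{Sanda}.

\subsection{Clifford families}

Let $A$ be a strictly unital $A_\infty$-algebra with $m_0=m_1=0$.

\begin{definition}
A \emph{Clifford family} on $A$, with potential $P\in R$, is an element $b\in A^{\mathrm{odd}}\otimes\n$ such that $\sum_km_k(b,\dots,b)=P\cdot1$, and such that the $2^n$ ordered products of distinct elements $\partial_ib(0)$ form a basis of $A$.
\end{definition}

Fix such a family and put $f_i=\partial_iP$. The terms of order at most two in the defining equation show that $P\in\n^2$ and that $(A,\cdot)$ is the Clifford algebra of $-P_2$, where $P_2$ is the quadratic part of $P$.

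Inserting $b$ into the operations in all possible ways gives $\cK=A\otimes R$ an $R$-linear differential $d$ and product. The curvature $P\cdot1$ drops out of the relations by strict unitality. Differentiating the defining equation shows that $v_i=\partial_ib$ satisfies $dv_i=f_i\cdot1$. For $I=\{i_1<\dots<i_k\}$ put $v_I=v_{i_1}\cdot(v_{i_2}\cdot(\cdots v_{i_k}))$, and write $v_{\mathrm{top}}$ for the product of all $n$ elements. The $v_I$ form an $R$-basis by Nakayama's lemma, so the Leibniz rule gives an isomorphism of complexes
\begin{equation}\label{eqKoszul}
\cK\cong K(f).
\end{equation}
In particular $J\cdot1\subset\rH(\cK)$ is a copy of $J$, and it is all of $\rH(\cK)$ if $J$ is finite-dimensional.

Let $R'$ be the $R$-module of continuous functionals on $R$, and put $\cK'=\cK\otimes_RR'$. The $\kk$-linear dual of $\cK'$ is $\Hom_R(\cK,R)$. For a normalised Hochschild cochain $\phi$ of $A$, and for $a\otimes\delta\in\cK'$, define
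\[
\ev(\phi)=\sum_k\phi_k(b,\dots,b)\in\cK,\qquad
\chi(a\otimes\delta)=\delta\Big(\sum_ka[\underbrace{b|\cdots|b}_k]\Big).
\]
The second expression is a finite Hochschild chain of $A$. Both maps commute with differentials up to sign, because the remaining terms have $P\cdot1$ in a normalised slot. The formulae for the cup and cap products show that on cohomology $\ev$ is a unital algebra homomorphism, and that
\begin{equation}\label{eqCap}
\phi\cap\chi(c)=\pm\chi(\ev(\phi)\cdot c).
\end{equation}
For a cycle $c\in\cK'$, let $\delta_c\in R'$ be its coefficient of $v_{\mathrm{top}}$. By \eqref{eqKoszul} this is killed by each $f_i$, so it is a continuous functional on $J$.

\subsection{The diagonal factorisation}

Let $M=A\otimes S$, with the odd operator
\[
d(z)=\sum m\big(b(x),\dots,b(x),z,b(y),\dots,b(y)\big).
\]
The $A_\infty$-relations give $d^2=P(y)-P(x)$, and $M/(t)=\cK$. Write $P(y)-P(x)=\sum t_iw_i$ with $w_i\in S$. The Koszul factorisation of this function is
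\[
\cD=S\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_n),\qquad d_\cD=\sum_i(t_i\theta_i+w_i\iota_i),
\]
where $\theta_i$ acts by wedge product and $\iota_i$ is the dual contraction. Its restriction $\cD_0$ to $x=0$ is the stabilised residue field of $P(y)$.

We recall a standard fact; compare \cite[Section 4]{Dyckerhoff}. For any factorisation $N$ of $P(y)-P(x)$, the chain map
\begin{equation}\label{eqStab}
\Hom_S(\cD,N)\to N/(t),\qquad F\mapsto F(1),
\end{equation}
is a surjective quasi-isomorphism. Indeed, the part of the differential given by $\sum t_i\theta_i$ makes the source a Koszul resolution of $N/(t)$. A $\kk$-linear contraction of this resolution raises the Koszul degree, and the rest of the differential does not lower it. So the homological perturbation lemma applies and leaves the projection unchanged. The same argument works for $\cD_0$.

\begin{lemma}\label{lemDiagonal}
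There is an isomorphism of factorisations $F:\cD\to M$ with $F(1)\equiv1$ modulo $(t)$.
\end{lemma}

\begin{proof}
By \eqref{eqStab}, the cocycle $1\in\cK$ lifts to an even $F$ with $dF=Fd_\cD$. Both differentials vanish at $x=y=0$. Differentiating there in $x_i$ gives $(\partial_{x_i}d)F(0)=F(0)\,\partial_{x_i}d_\cD$. At the origin, $\partial_{x_i}d$ is left multiplication by $-v_i(0)$. The image of $F(0)$ is therefore a left ideal of $A$ containing $1$. So $F(0)$ is surjective, and $F$ is an isomorphism because both modules have rank $2^n$.
\end{proof}

\begin{proposition}\label{propEnd}
The algebra $A$ is quasi-isomorphic to $\End(\cD_0)$, and $\ev:\HH^*(A)\to\rH(\cK)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $M_0=M|_{x=0}\cong\cD_0$. The formula
\[
\Phi_k(a_1,\dots,a_k)(z)=\pm\sum m(a_1,\dots,a_k,z,b(y),\dots,b(y))
\]
defines an $A_\infty$-homomorphism $\Phi:A\to\End(M_0)$, the localised mirror functor of Cho--Hong--Lau \cite{CHL}. The composite of $\Phi_1$ with the quasi-isomorphism $\End(M_0)\to A$ from \eqref{eqStab} is $a\mapsto\pm a$. Hence $\Phi$ is a quasi-isomorphism.

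For the second claim we follow the proof of \cite[Theorem C]{SmithHH}. The map $\Phi$ induces an isomorphism $\HH^*(A)\to\HH^*(A,\End M_0)$. Cochains for the target are the $R$-linear pre-morphisms $\psi$ from the left $A$-module $M_0$ to itself. Up to sign, $\psi\mapsto\sum_k\psi_k(b,\dots,b)(1)$ is a chain map to $\cK$ which respects the complete $\n$-adic filtrations. On graded pieces it is the Yoneda quasi-isomorphism $\hom_A(A,A)\to A$, tensored with $\n^j/\n^{j+1}$. So it is a quasi-isomorphism. By strict unitality, the composite of the two maps is $\pm\ev$.
\end{proof}

\subsection{The Mukai pairing}

\begin{proposition}\label{propMukai}
For homogeneous cycles $c,c'\in\cK'$ we have
\[
\langle\chi(c),\chi(c')\rangle_{\mathrm{Muk}}=\pm(\delta_c\otimes\delta_{c'})(\beta).
\]
\end{proposition}

\begin{proof}
Let $\cK_x$ and $\cK_y$ be copies of $\cK$ in the two sets of variables. Using the products with $b(x)$ and $b(y)$ inserted, define chain maps $l:\cK_x\to\End M$ and $r:\cK_y\to\End M$ by
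\[
l_a(z)=a\cdot z,\qquad r_{a'}(z)=(-1)^{|a'||z|}z\cdot a'.
\]
Substitute the chains $\sum a[b(x)|\cdots|b(x)]$ and $\sum a'[b(y)|\cdots|b(y)]$ into \eqref{eqMukai}. Each way of inserting copies of $b$ into $m_2(a,m_2(z,a'))$ occurs exactly once. These copies contribute no signs, as their shifted degree is even. The pairing is therefore obtained, up to sign, by evaluating the chain map
\[
\tau:\cK_x\otimes\cK_y\to S,\qquad\tau(a\otimes a')=\str(l_ar_{a'})
\]
on $c\otimes c'$. Since $c$ and $c'$ are cycles, we may change $\tau$ by an $R\otimes R$-linear homotopy.

By \eqref{eqKoszul}, $\cK$ is the tensor product of the two-term complexes $K(f_i)$. An odd operator $\xi_i$ with $[d,\xi_i]=f_i(x)$ defines a chain map $K(f_i)\to\End M$ sending $1$ to $\id$. Adding an exact term to $\xi_i$ changes this map by a homotopy. The $A_\infty$-relation with three inputs says that $a\otimes\tilde a\mapsto l_{a\cdot\tilde a}$ is homotopic to $a\otimes\tilde a\mapsto l_al_{\tilde a}$. By iteration, $l$ is homotopic to the product of the $n$ chain maps defined by
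\[
\xi_i=l_{v_i}=-\partial_{x_i}d .
\]
Likewise $r$ is homotopic to the product, in reverse order, of the maps defined by $r_{v_i}=\partial_{y_i}d$.

Now conjugate by the isomorphism $F$ of Lemma~\ref{lemDiagonal}. For any partial derivative $\partial$ we have
\[
F^{-1}(\partial d)F=\partial d_\cD-[d_\cD,F^{-1}\partial F].
\]
Hence $\tau$ is homotopic to the map
\begin{equation}\label{eqStr}
v_I\otimes v_{I'}\mapsto\pm\str_\cD\Big(\prod_{i\in I}\partial_{x_i}d_\cD\prod_{j\in I'}\partial_{y_j}d_\cD\Big).
\end{equation}

Each factor here is an $S$-linear combination of the $2n$ operators $\theta_i$ and $\iota_i$. Writing the exterior algebra as $\bigotimes_i\bigwedge(\theta_i)$, we see that a word which omits one of these operators has supertrace zero. On words using each exactly once, the supertrace is $\pm1$ and is alternating. So \eqref{eqStr} vanishes except on $v_{\mathrm{top}}\otimes v_{\mathrm{top}}$, where it is, up to sign, the determinant of the coefficients of
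\[
\partial_{x_j}d_\cD=-\theta_j+\sum_i(\partial_{x_j}w_i)\iota_i,\qquad
\partial_{y_j}d_\cD=\theta_j+\sum_i(\partial_{y_j}w_i)\iota_i .
\]
Adding the first set of rows to the second shows that this determinant is $\pm\det B$, where $B_{ij}=(\partial_{x_j}+\partial_{y_j})w_i$. Finally, apply $\partial_{x_j}+\partial_{y_j}$ to $P(y)-P(x)=\sum t_iw_i$. We get $f_j(y)-f_j(x)=\sum t_iB_{ij}$, so $\det B$ represents $\beta$.
\end{proof}

\subsection{The image of the diagonal class}

Suppose now that $A$ is the endomorphism algebra of an object of $\cF$, and put $\kappa=\ev\circ\,\CO:\QH^*(X)\to\rH(\cK)$. This is a unital algebra homomorphism by (F1).

The functional $\tr\circ\chi$ on $\rH(\cK')$ is represented by a cocycle in $\Hom_R(\cK,R)$, which we also call $\tr$. Put $u=\tr(v_{\mathrm{top}})\in J$. The chain map $\cK\to\Hom_R(\cK,R)$ given by $a\mapsto\tr(a\cdot{-})$ is an isomorphism modulo $\n$ by (F2), and hence an isomorphism. So the pairing $(a,c)=\tr(a\cdot c)$ identifies $\rH(\cK)$ with the dual of $\rH(\cK')$. By (F2) and \eqref{eqCap},
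\begin{equation}\label{eqAdjoint}
\langle\alpha,\OC\chi(c)\rangle_X=\pm(\kappa(\alpha),c).
\end{equation}

\begin{theorem}\label{thmGeneral}
If $\beta=0$ then $(\kappa\otimes\kappa)(\Delta_X)=0$. Otherwise $u$ is a unit and
\[
(\kappa\otimes\kappa)(\Delta_X)=\pm(u^{-1}\otimes u^{-1})\beta.
\]
If two objects with Clifford families have vanishing Floer cohomology with each other in $\cF$, then their maps satisfy $(\kappa_1\otimes\kappa_2)(\Delta_X)=0$.
\end{theorem}

\begin{proof}
Expand $\langle\OC\chi(c),\OC\chi(c')\rangle_X$ in dual bases of $\QH^*(X)$. By \eqref{eqAdjoint} and (F3), the pairing of $(\kappa_1\otimes\kappa_2)(\Delta_X)$ with $c\otimes c'$ is $\pm\langle\chi(c),\chi(c')\rangle_{\mathrm{Muk}}$. These pairings determine the tensor. The last assertion follows, and so does the first, by Proposition~\ref{propMukai}.

Koszul self-duality identifies $\Hom_R(\cK,R)$ with $K(f)$, taking the functional `coefficient of $v_{\mathrm{top}}$' to $1$. The class of $\tr$ becomes $u$ plus classes of positive Koszul degree. The ideal $\Bez$ kills the latter by Lemma~\ref{lemBez}(ii), so
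\[
(g\cdot1,c)=\delta_c(ug)\qquad\text{for all }g\in\Bez.
\]
Thus multiplication by $u$ is injective on $\Bez$. If $\beta\neq0$ then $\Bez$ is a non-zero module of finite length, so $u\notin\n$. The same formula then shows that $(u^{-1}\otimes u^{-1})\beta$ pairs with $c\otimes c'$ to give $(\delta_c\otimes\delta_{c'})(\beta)$. Proposition~\ref{propMukai} completes the proof.
\end{proof}

\section{Proof of the main results}\label{secProofs}

\subsection{A single critical point}\label{sscSingle}

In setting (N), the operations on $\rH^*(L;\Lambda_0)$ are strictly unital and cyclic, and have the form $m_k=\sum_{E\in G}T^Em_{k,E}$ for a discrete monoid $G\subset[0,\infty)$ \cite{AFOOO,Fukaya}. We use a flat metric on $L$. Harmonic forms are then closed under products, so the $m_{k,0}$ are just the operations of the exterior algebra. By Gromov compactness, for each $E$ there is an $N_E$ such that $m_{k,E}$ has degree at least $2-k-N_E$. So $m_{k,E}$ vanishes when too many of its inputs lie in $H'$, and inserting elements of $H'\otimes\Lambda_0$ causes no convergence problems.

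\begin{proposition}\label{propFamily}
In either setting, let $p$ be a critical point. Then a minimal model $A$ of the Floer algebra of $L_p$ has a Clifford family whose potential $P$ is the expansion of $W-W(p)$ at $p$. Moreover $\rH(\cK)=\HF_p$ and $\kappa=\kappa_p$, compatibly with the inclusions of $J_p$.
\end{proposition}

\begin{proof}
In setting (N), let $A$ be $\rH^*(L;\Lambda)$ with the operations deformed by $b(p)$, and take the family $b(p+x)-b(p)$. We have $\partial_ib(p)\in e_i+H'\otimes\Lambda_0$, and modulo $\Lambda_+$ the product is the exterior product. So the ordered products of the $\partial_ib(p)$ form a basis. Also $m_1(\partial_ib(p))=\partial_iW(p)\cdot1=0$, so $m_1=0$ by the Leibniz rule. The last assertion is the definition of $\HF_p$ and $\kappa_p$ in this setting.

In setting (M), the Floer algebra at any critical point is quasi-isomorphic to $\cB=\End(\cD_0)$, by \cite[Theorem 5]{SmithSF}; see also \cite[Section 3.1]{Smith} and \cite[Theorem G]{SmithHH}. Let $d_0$ be the differential of $\cD_0$, and put $b'=d_0-d_\cD\in\cB[[x]]$. Then
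\[
m_1(b')+m_2(b',b')=[d_0,b']-b'^2=d_0^2-d_\cD^2=P(x).
\]
The element $\partial_ib'(0)$ is $\theta_i$ plus a combination of contractions. By \eqref{eqStab}, the ordered products of these elements form a basis of $\rH(\cB)$. Pushing $b'$ forward along a strictly unital quasi-isomorphism from $\cB$ to a minimal model $A$ gives the required family.

By \cite[Theorems A--C and G]{SmithHH} there is an algebra isomorphism $\HF_p^{\mathrm{op}}\to\HH^*(\cB)$ which takes $\kappa_p$ to $\CO$, and takes $g\cdot1$ to the length-zero cochain $g(y)\id$. Passing to the opposite algebra is harmless, since the image of $\kappa_p$ is central. Compose this with $\HH^*(\cB)\cong\HH^*(A)$ and with the isomorphism $\ev$ of Proposition~\ref{propEnd}. Evaluation is natural under strictly unital quasi-isomorphisms, so we may compute the image of $g\cdot1$ using $b'$. It is $g(y)\id$ in $\End(\cD)$. This is cohomologous to $g(x)\id$, because $t_i=[d_\cD,\iota_i]$. So $g\cdot1$ is sent to $g\cdot1$.
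\end{proof}

\subsection{Combining critical points}

\begin{lemma}\label{lemOrth}
If $p\neq q$ are critical points with $W(p)=W(q)$, then $\HF^*(L_p,L_q)=0$.
\end{lemma}

\begin{proof}
A non-trivial rank one local system on a torus has no cohomology. This deals with setting (M), by the Oh spectral sequence, and with points of different charts in setting (N).

Suppose $p$ and $q$ lie in the same chart, and let $\epsilon$ be the valuation of $q-p$. Then $b(q)-b(p)=T^\epsilon(w+\cdots)$, where the dots have positive valuation and $w\in\rH^{\mathrm{odd}}(L;\CC)$ has non-zero component in degree $1$. The differential from $L_p$ to itself vanishes. So the differential from $L_p$ to $L_q$ is $T^\epsilon$ times an operator which reduces modulo $\Lambda_+$ to multiplication by $w$, up to sign. Since $w$ belongs to a set of free generators of the exterior algebra, this reduction has rank $2^{n-1}$. The differential therefore has rank at least $2^{n-1}$, and the complex is acyclic.
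\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Equation \eqref{eqMain} follows from Theorem~\ref{thmGeneral}, Proposition~\ref{propFamily} and Lemma~\ref{lemOrth}. If $\beta_p=0$ then any unit will do for $u_p$.

Let $\ell$ be an even functional on $\HF_p$, and put $\alpha=(\ell\kappa_p\otimes\id)(\Delta_X)$. By \eqref{eqMain}, $\kappa_q(\alpha)=0$ for $q\neq p$. By Lemma~\ref{lemBez}(i), $\kappa_p(\alpha)$ runs over all of $\Bez_p$ as $\ell$ varies. This proves (i). In particular there are only finitely many isolated critical points.

Give $\prod_{p\text{ isolated}}J_p$ the pairing in (iii). By Lemma~\ref{lemBez}(iii) and \eqref{eqMain}, its inverse tensor is $(\kappa\otimes\kappa)(\Delta_X)$. Equivalently, the adjoint $\kappa^*$ of $\kappa$ satisfies $\kappa\kappa^*=\id$. So $\kappa$ is surjective, $\kappa^*$ is an isometry onto $K^\perp$, and $\QH^*(X)=K\oplus K^\perp$. Since $K$ is an ideal in a Frobenius algebra, so is $K^\perp$. This proves (ii) and (iii).
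\end{proof}

\begin{remark}
In setting (N) without bulk, the case of (F3) with different potential values can be replaced by the divisor axiom for $\CO$. This axiom says that $\kappa_p(c_1)$ is $m_0^b$ with each disc weighted by half its Maslov index. Let $\mathrm{Gr}$ be the degree operator on $\rH^*(L)$. A term $m_k(b_1,\dots,b_k)$ of Maslov index $\mu$ has degree $2-\mu+\sum(\deg b_i-1)$, so
\[
0=\mathrm{Gr}(m_0^b)=2W\cdot1-2\kappa_p(c_1)+d\big((\mathrm{Gr}-1)b\big).
\]
Hence $\kappa_p(c_1)=W$ in cohomology, and $\kappa_p$ factors through the generalised $W(p)$-eigenspace of $c_1\star$. Distinct generalised eigenspaces are orthogonal, which gives \eqref{eqMain} when $W(p)\neq W(q)$. This addresses \cite[Remark 1.9(iv)]{Smith}.
\end{remark}

\subsection{Toroidal subcategories}

\begin{proof}[Proof of Theorem~\ref{thmD}]
By Propositions~\ref{propEnd} and~\ref{propFamily}, the Floer algebra $A$ is quasi-isomorphic to the endomorphism algebra of the stabilised residue field of $P$. An isolated singularity in characteristic zero is finitely determined, so after a formal coordinate change $P$ is a polynomial. Dyckerhoff \cite[Corollary 5.3, Theorem 5.7 and Section 7]{Dyckerhoff} shows that this endomorphism algebra is then smooth, with split-closed triangulated envelope $\mf(R,P)$.

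By \eqref{eqAdjoint}, the image of $\OC\circ\chi$ is $(\ker\kappa_p)^\perp=Q_p$. So it contains the unit $e$ of $Q_p$. Let $U$ be an object of the corresponding summand, meaning that $\CO(e)$ restricts to $1_U$. By (F2) and (F3), $1_U$ lies in the image of the map $\HH_*(A)\to\HF^*(U,U)$ adjoint to the Mukai pairing. Sanda's version of Abouzaid's criterion \cite[Section 2.6]{Sanda} states that in a cyclic category this implies that $L_p$ split-generates $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmE}]
Call the two objects $T_1$ and $T_2$, with minimal algebras $A_1,A_2$ and maps $\kappa_1,\kappa_2$. A Clifford algebra with generators $v_j$ has odd derivations $\iota_i$ satisfying $\iota_iv_j=\delta_{ij}$. Applying those indexed by a longest monomial in a non-zero element gives a non-zero scalar. Hence:
\begin{equation}\label{eqSimple}
\text{a non-zero ideal preserved by every }\iota_i\text{ is the whole algebra.}
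\end{equation}

The surjections $\kappa_1$ and $\kappa_2$ have the same kernel, so \eqref{eqMain} gives $(\kappa_1\otimes\kappa_2)(\Delta_X)\neq0$. By Theorem~\ref{thmGeneral}, the two potential values agree and $V=\HF^*(T_1,T_2)$ is non-zero. We claim that $V$ is a faithful $A_2$-module.

Let $N=\hom(T_1,T_2)[[y]]$, with differential deformed by the family $b(y)$ on $T_2$. Choose $\alpha_i\in Q_p$ with $\kappa_2(\alpha_i)=y_i$, and a normalised cocycle $\phi$ representing $\CO(\alpha_i)$. As $\alpha_i$ is nilpotent, $\kappa_1(\alpha_i)$ vanishes at $x=0$. So the length-zero part of $\phi$ at $T_1$ is zero. The cocycle equation now says that $z\mapsto\sum\phi(z,b(y),\dots,b(y))$ is, up to sign, a null-homotopy of right multiplication by $\ev(\phi)$ on $N$. Since $\ev(\phi)$ is cohomologous to $y_i\cdot1$, there are odd operators $h_i$ on $N$ with $[d,h_i]=y_i$.

Differentiating in $y_j$ at the origin gives $[r_{v_j},h_i]=\delta_{ij}$ on $V$. It follows that $[h_i,r_a]=r_{\iota_ia}$ on $V$ for all $a\in A_2$. So the annihilator of $V$ is preserved by every $\iota_i$, and it is zero by \eqref{eqSimple}. This proves the claim.

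Suppose $a\in A_2$ satisfies $\tr(w\cdot z\cdot a)=0$ for all $w\in\HF^*(T_2,T_1)$ and $z\in V$. By (F2) we get $z\cdot a=0$ for all $z$, so $a=0$. The products $w\cdot z$ therefore span $A_2$. Writing the unit as a sum of them exhibits $T_2$ as a summand of a finite sum of shifts of $T_1$.

The split-closed triangulated envelope of $\cF$ has finite-dimensional morphism spaces, so it is Krull--Schmidt. Let $Z$ be an indecomposable summand of $T_1$, with idempotent $\varepsilon$. The ideal $A_1\varepsilon A_1$ equals its own square, so it is preserved by derivations, and is all of $A_1$ by \eqref{eqSimple}. Hence $T_1$ is a summand of a sum of shifts of $Z$, and we may write
\[
T_i\cong Z^{\oplus a_i}\oplus Z[1]^{\oplus a_i'}\qquad(i=1,2).
\]
From $2^n=\dim A_i=(a_i+a_i')^2\dim\End^*(Z)$ we get $a_1+a_1'=a_2+a_2'$. If this number is $1$, or if $Z\cong Z[1]$, we are done. Otherwise both $T_i$ are decomposable, so neither $A_i$ is an exterior algebra. Each $A_i$ then contains an invertible odd element, so $T_i\cong T_i[1]$. This forces $a_i=a_i'$, and hence $T_1\cong T_2$.
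\end{proof}

\subsection{Constructing charts}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $c$ be a variable in $H'$ and write $m_0^{x+c}=\sum_{E\in G}T^EF_E(x,c)$. By Section~\ref{sscSingle}, each $F_E$ is a polynomial in $c$ with coefficients in $\rH^{\mathrm{even}}(L;\CC)[[x]]$, and $F_0=0$. Call a coefficient \emph{trivial} if it is a constant multiple of $1$. Let $F=F_a$ be the first non-trivial one.

\emph{Step 1: the leading differential.} Write $m_k^b$ for the operations deformed by $b=x+c$. For odd $w$, the element $m_1^b(w)$ is the derivative of $m_0^b$ in the direction $w$, so it is divisible by $T^a$. The Leibniz rule for $m_1^b$ holds up to terms in which $m_0^b$ is an input of $m_3^b$. These have valuation greater than $a$, since $m_3^b$ kills the unit and vanishes modulo $\Lambda_+$. Products of the $e_i$ form a basis, so by induction on their length
\[
m_1^b=T^aD_b+\text{higher powers of }T,
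\]
where $D_b$ is an odd derivation of the exterior algebra. Evaluating on the $e_i$ gives $D_b=\sum_i\partial_{x_i}F\wedge\iota_i$, and evaluating on $w\in H'$ then gives
\begin{equation}\label{eqHJ}
\partial_wF=\sum_i\partial_{x_i}F\wedge\iota_iw .
\end{equation}

If $F(x,0)$ were trivial, then \eqref{eqHJ} and induction on the degree in $c$ would show that $F$ is trivial. So $F(x,0)$ is the coefficient used to define $W^{\min}$. Equation \eqref{eqHJ} also shows that the degree zero component of $F$ is $W^{\min}$ for every $c$. Put $D^0=\sum_i\partial_iW^{\min}\iota_i$. By \eqref{eqHJ} once more, adding an element $c'$ of degree $k+1$ to $c$ leaves the components of $F$ of degree less than $k$ unchanged, and adds $D^0c'$ to the component of degree $k$.

\emph{Step 2: solving at leading order.} The $\partial_iW^{\min}$ form a regular sequence, so $D^0$ is exact in positive degrees. Suppose we have $c(x)\in H'[[x]]$ such that $F(x,c(x))-W^{\min}$ has lowest component $Y$, of degree $k\geq2$. The relation $m_1^b(m_0^b)=0$ gives $D_bF=0$, and in degree $k-1$ this says $D^0Y=0$. By Step 1 we can remove $Y$ by changing $c(x)$ in degree $k+1$. After finitely many such changes we reach $\bar b=x+c(x)$ with $F(\bar b)=W^{\min}$.

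Put $D=D_{\bar b}$. The chain rule gives $D(\partial_i\bar b)=\partial_iW^{\min}$. The $\partial_i\bar b$ freely generate the exterior algebra over $\CC[[x]]$, and they define the same decreasing filtration by degree as the $e_i$. So $D$ is again a Koszul differential. Every even $D$-closed element with no degree zero component therefore lies in $D(H'[[x]])$.

\emph{Step 3: higher orders.} Put $\widetilde F=\sum_{E\geq a}T^{E-a}F_E$, so that $m_0^b-T^a\widetilde F(b)$ is a constant multiple of $1$. The exponents $E-a$ generate a discrete monoid $G'$. Suppose $b\in x+H'\otimes\cO$ has exponents in $G'$ and leading term $\bar b$. If $\widetilde F(b)$ is not a multiple of $1$, let $T^\epsilon Y$ be the leading term of its part of positive degree. Then $\epsilon>0$, and $m_1^b(m_0^b)=0$ gives $DY=0$. By Step 2, $Y=Dc'$ with $c'\in H'[[x]]$. Replacing $b$ by $b-T^\epsilon c'$ removes this term and changes nothing of lower order. As $G'$ is discrete, the process converges to a chart. Its potential is a constant plus $T^aP$, where $P\in\cO$ has leading term $W^{\min}$.

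\emph{Step 4: counting critical points.} The Koszul complex of the $\partial_iP$ over $\cO$ is a perturbation, of positive valuation, of that of the $\partial_iW^{\min}$. By the homological perturbation lemma, $\cO/(\partial_1P,\dots,\partial_nP)$ is a free $\Lambda_0$-module of rank $r$. Let $C$ be the $r$-dimensional $\Lambda$-algebra obtained by inverting $T$. Each $x_i$ acts nilpotently modulo $\Lambda_+$, and $\Lambda$ is algebraically closed. So $C$ is the product of finitely many quotients $C/(x-p)^N$ with $p\in\Lambda_+^n$, for any large $N$. Translation by $p$ is an automorphism of $\cO$, so each such quotient equals $J_p/(x-p)^N$. As it is independent of $N$, Nakayama's lemma shows that it equals $J_p$. Hence $\sum_p\dim J_p=r$, and Theorem~\ref{thmA} gives the factors of $\QH^*(X)$.

\emph{Low dimensions.} If $n=1$ then $m_0^x$ is automatically a multiple of $1$. If $n=2$, write $m_0^x=W\cdot1+g\cdot\mathrm{vol}$. If $g\neq0$ then $m_1^x(m_0^x)=0$ gives $m_1^x(\mathrm{vol})=0$. By cyclicity,
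\[
\partial_iW=\pm\langle m_1^x(e_i),\mathrm{vol}\rangle=\pm\langle e_i,m_1^x(\mathrm{vol})\rangle=0,
\]
so $W$ is constant.
\end{proof}

\section{Worked examples}\label{secExamples}

\subsection{The five-point blowup of the plane}

The monotone five-point blowup $X$ of $\CC\mathbb P^2$ contains a monotone torus with
\[
W=\frac{(1+z_1)^2(1+z_2)^2}{z_1z_2}-4,
\]
by \cite[Table 1]{PT}. Suppose $\kk$ does not have characteristic $2$. The only isolated critical point is $(1,1)$, and it is non-degenerate. So \cite[Theorem A]{Smith} yields one field factor of $\QH^*(X)$.

The rest of the critical locus consists of two curves, meeting at $p=(-1,-1)$. In the coordinates $x_i=1+z_i$ we have
\[
J_p=\kk[[x_1,x_2]]/(x_1^2x_2,\,x_1x_2^2).
\]
By Lemma~\ref{lemBez}(iv), $\Bez_p$ is spanned by $x_1x_2$. Theorem~\ref{thmA} shows that this non-zero nilpotent is the image of a class in $\QH^*(X)$. The superpotential alone therefore detects the known fact that $\QH^*(X)$ is not semisimple.

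\subsection{An algebra without a chart}\label{sscSharp}

Fix $\sigma,\epsilon>0$. Consider the Clifford algebra over $\Lambda_0$ on anticommuting generators $e_1,e_2,e_3$ with $e_i^2=T^\sigma$. The element $\gamma=e_1e_2e_3$ commutes with everything in the ungraded sense, and $\gamma^2=-T^{3\sigma}$. The graded commutator $d=T^{\epsilon-\sigma}[\gamma,{-}]$ is a differential, defined over $\Lambda_0$ and zero modulo $\Lambda_+$. With the coefficient of $\gamma$ as trace, this gives a cyclic unital filtered deformation of the cohomology of the $3$-torus.

For $b=x+s\gamma$ we have
\[
m_0^b=db-b^2=2(T^{\epsilon-\sigma}-s)\,\gamma x+\text{a multiple of }1 .
\]
At $s=0$ the degree zero component is $-T^\sigma(x_1^2+x_2^2+x_3^2)$, which has a non-degenerate critical point. But a chart must have $s=T^{\epsilon-\sigma}$, so one exists if and only if $\epsilon\geq\sigma$. This is exactly the range in which $W^{\min}$ has an isolated critical point. Thus the criterion of Theorem~\ref{thmC} is sharp in this family. We do not know whether the case $\epsilon<\sigma$ arises from a Lagrangian torus.

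\begin{thebibliography}{99}

\bibitem{AFOOO} M.~Abouzaid, K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.

\bibitem{Auroux} D.~Auroux, \emph{Holomorphic discs of negative Maslov index and extended deformations in mirror symmetry}, arXiv:2309.13010.

\bibitem{CHL} C.-H.~Cho, H.~Hong and S.-C.~Lau, \emph{Localized mirror functor for Lagrangian immersions, and homological mirror symmetry for $\mathbb P^1_{a,b,c}$}, J. Differential Geom. 106 (2017).

\bibitem{CLS} C.-H.~Cho, S.~Lee and H.-S.~Shin, \emph{Pairings in mirror symmetry between a symplectic manifold and a Landau--Ginzburg $B$-model}, arXiv:1810.11172.

\bibitem{Dyckerhoff} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem{Fukaya} K.~Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).

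\bibitem{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian Floer theory and mirror symmetry on compact toric manifolds}, Ast\'erisque 376 (2016).

\bibitem{Ganatra} S.~Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem{GPS} S.~Ganatra, T.~Perutz and N.~Sheridan, \emph{Mirror symmetry: from categories to curve counts}, arXiv:1510.03839.

\bibitem{PT} J.~Pascaleff and D.~Tonkonog, \emph{The wall-crossing formula and Lagrangian mutations}, Adv. Math. 361 (2020).

\bibitem{PV} A.~Polishchuk and A.~Vaintrob, \emph{Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations}, Duke Math. J. 161 (2012).

\bibitem{Sanda} F.~Sanda, \emph{Computation of quantum cohomology from Fukaya categories}, arXiv:1712.03924.

\bibitem{SS} G.~Scheja and U.~Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. 278/279 (1975).

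\bibitem{STV} E.~Shelukhin, D.~Tonkonog and R.~Vianna, \emph{Geometry of symplectic flux and Lagrangian torus fibrations}, arXiv:1804.02044.

\bibitem{SheridanFano} N.~Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).

\bibitem{SheridanHodge} N.~Sheridan, \emph{Formulae in noncommutative Hodge theory}, J. Homotopy Relat. Struct. 15 (2020).

\bibitem{SmithSF} J.~Smith, \emph{Superfiltered $A_\infty$-deformations of the exterior algebra, and local mirror symmetry}, J. Lond. Math. Soc. 104 (2021).

\bibitem{SmithHH} J.~Smith, \emph{Hochschild cohomology of the Fukaya category via Floer cohomology with coefficients}, SIGMA 22 (2026), 013; arXiv:2308.03438.

\bibitem{Smith} J.~Smith, \emph{Quantum cohomology and Fukaya summands from monotone Lagrangian tori}, arXiv:2409.07922.

\bibitem{vSW} D.~van Straten and T.~Warmt, \emph{Gorenstein-duality for one-dimensional almost complete intersections---with an application to non-isolated real singularities}, arXiv:1104.3070.

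\end{thebibliography}

\end{document}
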